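\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\L}{\Lambda}
\renewcommand{\d}{{\rm d}}
\newcommand{\e}{{\rm e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Kcal}{\mathcal{K}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Vcal}{\mathcal{V}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[Continuity of the Bose--Einstein transition]{Continuity of the Bose--Einstein transition in the Bose--Hubbard gas at every coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}
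\subjclass[2020]{Primary 82B10; 82B26; 82B27; 60K35}
\keywords{Bose--Einstein condensation (BEC), Bose--Hubbard model, HYL model, continuous phase transition, symmetry breaking, switching identities, infrared bound}

\begin{abstract}
We determine the order of the Bose--Einstein transition for bosons on $\Z^d$ with an on-site repulsion of arbitrary strength $0<U<\infty$. For $d\ge3$ at every temperature, and for $d\ge2$ in the ground state, we prove that the condensate density has a thermodynamic limit, that this limit is the square of the spontaneous order parameter, and that it depends continuously on temperature, chemical potential and coupling. The particle density is continuous too, and there is no latent heat. A transition occurs for every such temperature and coupling, and at positive temperature the susceptibility diverges there. Thus the first-order transition of the Huang--Yang--Luttinger (HYL) model, which is a truncation of this gas, is absent from the gas itself. The proof compares two independent copies of the gas. It uses neither reflection positivity nor a small parameter.
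\end{abstract}

\maketitle

\section{Introduction and main results}\label{sec-intro}

\noindent This paper concerns the way in which Bose--Einstein condensation (BEC) sets in when the particles repel each other. Our starting point is the large deviation analysis by Adams and Dickson \cite{AD} of a cycle version of the HYL model. They show for $d=3,4$ that at low temperature its pressure is not continuously differentiable in the chemical potential. The HYL model arises from a contact interaction by discarding all terms that are off-diagonal in momentum, so one wants to know whether the first-order transition survives when those terms are kept. We prove that on the lattice it does not, whatever the strength of the repulsion. Section~\ref{sec-discussion} describes the background, earlier work, and the origin of the ideas that we use.

\subsection{The model}\label{sec-model}
Let $\L=(\Z/L\Z)^d$. On the bosonic Fock space over $\L$, with creation and annihilation operators $a_x^*,a_x$ and $n_x=a_x^*a_x$, the Bose--Hubbard Hamiltonian is
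\begin{equation}\label{H}
H=\sum_{\{x,y\}\colon x\sim y}(a_x-a_y)^*(a_x-a_y)+\sum_{x\in\L}\Big(\frac U2n_x(n_x-1)-\mu n_x-h(a_x+a_x^*)\Big).
\end{equation}
Here $U\in(0,\infty)$ is the coupling, $\mu\in\R$ is the chemical potential, and $h\ge0$ is an auxiliary field that breaks the gauge symmetry. The physical gas has $h=0$. We write $Z(h)=\Tr\e^{-\beta H}$ and denote the grand canonical state by $\av{\cdot}=\av{\cdot}_h$. The pressure is $p_L=(\beta|\L|)^{-1}\log Z(h)$. The particle density, the energy density and the \emph{condensate density} are
\begin{equation}\label{densities}
\varrho_L=\av{n_0}_0,\qquad e_L=\frac{\av{H}_0}{|\L|},\qquad \varrho^{\rm cond}_L=\frac1{|\L|^2}\sum_{x,y\in\L}\av{a_x^*a_y}_0 .
\end{equation}
For $\beta=\infty$ all quantities are defined by letting $\beta\to\infty$ at fixed $L$. The limit $p=\lim_Lp_L$ exists (Lemma~\ref{L:moments}) and is convex in $h$. The \emph{spontaneous order parameter} is
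\[
m^*=\frac12\,\frac{\partial p}{\partial h}\Big|_{h=0+}.
\]
In $m^*$ the field is removed after the thermodynamic limit, whereas in \eqref{densities} it is removed before.

Our main task is to show that these two limits commute, uniformly in the parameters. To do so we superimpose a gas without field and a gas in a weak field, as described in Section~\ref{sec-rep}. The difference between the two gases is then carried by long open paths, along which it appears as a drift. The repulsion allows two nearby paths to be reconnected, and this makes a drift exponentially unlikely. A new infrared bound guarantees that there are enough distinct nearby paths.

The main results are in Section~\ref{sec-results}. Section~\ref{sec-tools} states the estimates behind them. These are proved in Sections~\ref{sec-proofs1} and~\ref{sec-proofs2}, and the latter ends with the proofs of the main results. Elementary moment bounds are collected in Appendix~\ref{app}.

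\subsection{Representation of two independent gases}\label{sec-rep}
Let $\beta<\infty$ and let time run on the circle $\R/\beta\Z$. A \emph{trajectory} is a nearest-neighbour path in $\L$ that moves forward in time for a finite duration $T>0$. It may wind around the circle several times. Its \emph{free weight} is $\e^{(\mu-2d)T}$ times Lebesgue measure on its jump times.

By the Feynman--Kac formula (see \cite{Gin} and, for this model, \cite[Section~2]{FFU}), combined with the Duhamel expansion in $h$, $Z(h)$ is the total weight of all finite collections of closed and open trajectories, counted with the usual symmetry factors. An open trajectory runs from a \emph{source} to a \emph{sink}. These \emph{field vertices} are summed over $\L$ and integrated against $h\,\d s$. If $n(x,s)$ is the number of particles at $x$ at time $s$, the product of the free weights is multiplied by
\[
\mathcal B(n)=\exp\Big\{-\frac U2\sum_x\int_0^\beta n(x,s)\big(n(x,s)-1\big)\,\d s\Big\}.
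\]
Put $A(s)=\e^{sH}A\e^{-sH}$. Products of such operators are understood to be time ordered, and normal ordered at equal times. Their expectation is $Z(h)^{-1}$ times the total weight of the configurations with one additional source for each $a_x^*(s)$ and one additional sink for each $a_x(s)$. We call these prescribed sources and sinks \emph{legs}.

Now take two independent configurations, of \emph{colours} $1$ and $2$, with the same $L,\beta,\mu,U$ and with fields $h_1,h_2$. Denote their occupation numbers by $n^{(1)},n^{(2)}$, and from now on write $n(x,s)$ for the sum. On each pair of particles of different colours, while they share a site, place \emph{bars} at the times of a Poisson process of rate $U$. Cut the trajectories at the bars and call the pieces \emph{strands}. The result is a \emph{coloured diagram}, and we denote its law by $\P_{h_1,h_2}$.

Two strands end at each bar and two begin there. Join the two that end, and separately join the two that begin. This splits the diagram into \emph{components}, which are closed loops or open paths. At a bar a component reverses its direction in time and changes its colour. Thus each component has two admissible colourings. If colour $1$ is drawn forward in time and colour $2$ backward, they are its two orientations.

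\begin{prop}\label{P:colour}
With respect to the product of the free weights of its strands, a coloured diagram with $b$ bars and $v_i$ field vertices of colour $i$ has weight
\begin{equation}\label{weight}
\frac{U^b\,h_1^{v_1}h_2^{v_2}\,\mathcal B(n^{(1)}+n^{(2)})}{Z(h_1)Z(h_2)}.
\end{equation}
The same formula holds in the presence of legs. In particular, given the uncoloured diagram, the components are coloured independently. The two colourings of a closed component are equally likely, and if $h_1=h_2$ the same is true for an open component.
\end{prop}

\subsection{Continuity of the transition}\label{sec-results}
The parameters $(\beta,\mu,U)$ range over
\[
\Pcal_d=(0,\infty]\times\R\times(0,\infty)\quad\text{for }d\ge3,\qquad \Pcal_2=\{\infty\}\times\R\times(0,\infty).
\]

\begin{theorem}[\textbf{Continuity of the condensate}]\label{THM-cond}
Let $d\ge2$. As $L\to\infty$, $\varrho_L^{\rm cond}$ converges locally uniformly on $\Pcal_d$. The limit $\varrho^{\rm cond}$ is continuous on $\Pcal_d$, and
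\[
\varrho^{\rm cond}=(m^*)^2 .
\]
\end{theorem}

\begin{theorem}[\textbf{Absence of first-order transitions}]\label{THM-first}
Let $d\ge2$ and $h=0$.
\begin{enumerate}
\item The density $\varrho_L$ converges locally uniformly on $\Pcal_d$ to a continuous function $\varrho$, and $\varrho=\partial p/\partial\mu$.
\item For $d\ge3$ and $\beta<\infty$, the energy density $e_L$ converges locally uniformly to a continuous function. The pressure is $C^1$ in $(\beta,\mu)\in(0,\infty)\times\R$.
\end{enumerate}
\end{theorem}

The next result shows that there is a transition to which these theorems apply. For $\beta<\infty$ the \emph{susceptibility} is $\chi_L=\sum_x\int_0^\beta\av{a_x^*(s)a_0}_0\,\d s$.

\begin{theorem}[\textbf{The critical points}]\label{THM-crit}
Fix $\beta$ and $U$ as in $\Pcal_d$. The set $\mathcal C=\{\mu\colon\varrho^{\rm cond}>0\}$ is an open subset of $(0,\infty)$ and contains all sufficiently large $\mu$. At every boundary point $\mu_{\rm c}$ of $\mathcal C$,
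\[
\lim_{\mu\to\mu_{\rm c}}\varrho^{\rm cond}(\mu)=\varrho^{\rm cond}(\mu_{\rm c})=0 .
\]
If $\beta<\infty$, then also $\liminf_{L}\chi_L(\mu)\ge|\mu-\mu_{\rm c}|^{-1}$ for all $\mu\in\R$.
\end{theorem}

\section{Correlation inequalities, removal of the field, and BEC}\label{sec-tools}

Fix $\beta_0\in(0,1]$ and $M\ge1$. Let $\Kcal_L$ be the set of parameters with $\beta_0\le\beta<\infty$, $|\mu|\le M$ and $M^{-1}\le U\le M$. For $d=2$ we also require $\beta\ge L$. From now on the parameters lie in $\Kcal_L$ and $0\le h\le1$. Constants $C$ depend only on $d,\beta_0,M$. Since all estimates are uniform in $\beta$, they pass to $\beta=\infty$.

For $0\le s\le\beta$ define the non-negative quantities
\[
m=\av{a_0},\qquad G(x,s)=\av{a_x^*(s)a_0},\qquad \widetilde G(x,s)=G(x,\beta-s),\qquad F(x,s)=\av{a_x(s)a_0}.
\]
They are even in $x$, and $F(x,s)=\av{a_x^*(s)a_0^*}$. We add a subscript $h$ when needed and omit the argument $s=0$. For momenta $k\in(2\pi/L)\Z^d\cap(-\pi,\pi]^d$ put
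\[
g_k(s)=\sum_x\e^{-{\rm i}kx}G(x,s),\qquad \nu_k=g_k(0).
\]
Thus $\nu_k$ is the mean occupation of the mode $k$. By Lemma~\ref{L:moments}, each $g_k$ is non-negative and Lipschitz with constant
\[
\kappa=\beta^{-1}+4d-\mu+2UG(0)\le C .
\]

\subsection{Switching identities and an infrared bound}\label{sec-IR}
A \emph{mark} of type $(x\to y,s)$ is a jump from $x$ to $y$ at time $s$ if $y\sim x$, and a particle at $(x,s)$ if $y=x$. Let $I(e,f)$ be the expected number of ordered pairs of marks of types $e$ and $f$ that lie on the same component. For jumps this is a density with respect to the jump times.

\begin{prop}\label{P:switch}
Let $h_1=h_2=h$.
\begin{enumerate}
\item $F(x,s)\le m^2\le G(x,s)$, and $\ h\sum_x\int_0^\beta(G-F)(x,s)\,\d s=m$.
\item Let $e=(x\to y,s)$ and $f=(x'\to y',0)$, where either $0<s<\beta$, or $s=0$ and the marks are particles at different sites. Then
\begin{equation}\label{same}
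I(e,f)=2\big[G(y-x',s)\,\widetilde G(x-y',s)-F(y-y',s)\,F(x-x',s)\big].
\end{equation}
\item For $x\ne y$, $O_x\in\{a_x,a_x^*,n_x\}$ and $O'_y\in\{a_y,a_y^*,n_y\}$,
\[
|\av{O_xO'_y}-\av{O_x}\av{O'_y}|\le C\,(G-F)(x-y).
\]
\end{enumerate}
\end{prop}

Lying on the same component is an equivalence relation, so its indicator is a positive semidefinite kernel. Together with \eqref{same} this yields the following bound.

\begin{theorem}[\textbf{Infrared bound}]\label{THM-IR}
For $j=1,\dots,d$, with $\mathbf e_j$ the $j$-th unit vector,
\begin{equation}\label{IR}
\frac1{|\L|}\sum_k\sin^2k_j\int_0^\beta g_k(s)g_k(\beta-s)\,\d s\le\frac12G(\mathbf e_j).
\end{equation}
Put $\omega(k)=\sum_j\sin^2k_j$. For every set $A$ of momenta on which $\omega>0$,
\begin{equation}\label{IR2}
\frac1{|\L|}\sum_{k\in A}\nu_k\le\Big(\frac{2dG(0)}{\beta}\Big)^{\frac12}\Big(\frac1{|\L|}\sum_{k\in A}\omega(k)^{-1}\Big)^{\frac12}+\big(4d\kappa G(0)\big)^{\frac13}\Big(\frac1{|\L|}\sum_{k\in A}\omega(k)^{-\frac12}\Big)^{\frac23}.
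\end{equation}
\end{theorem}

Write $\Av_rf=r^{-2d}\sum_{x,y\in\{1,\dots,r\}^d}f(x-y)$. The next statement says that the condensate can be read off in a cube whose size does not depend on $L$ or $h$.

\begin{prop}\label{P:cluster}
There is a function $\eps(r)$, tending to $0$ as $r\to\infty$, such that for every $r$, every $h\in(0,1]$ and all $L\ge L(r,h)$, uniformly on $\Kcal_L$,
\[
|\Av_rG_0-\varrho_L^{\rm cond}|\le\eps(r),\qquad 0\le\Av_rG_h-m_h^2\le\Av_r(G_h-F_h)\le\eps(r).
\]
\end{prop}

\subsection{Removal of the field}\label{sec-removal}
We now give the two gases different fields. Under $\P_{0,h}$, let $I_{0,h}(x,y)$ be the expected number of pairs formed by a particle at $(x,0)$ and a particle at $(y,0)$ on the same component. Although \eqref{same} is no longer available, decay of correlations in just one of the two gases still makes the components sparse.

\begin{prop}\label{P:mixed}
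For $x\ne y$, $\ I_{0,h}(x,y)\le C\sqrt{(G_h-F_h)(x-y)}$.
\end{prop}

This is the geometric input for the central estimate of the paper.

\begin{theorem}[\textbf{Uniform removal of the field}]\label{THM-removal}
Let $O=a_x^*a_0$ for a fixed $x\in\Z^d$, or let $O=n_0(n_0-1)$. Then
\[
\lim_{h\downarrow0}\ \limsup_{L\to\infty}\ \sup_{\Kcal_L}\big|\av{O}_h-\av{O}_0\big|=0 .
\]
\end{theorem}

\noindent\textbf{Conclusion.} At fixed $h>0$ the densities are close to difference quotients of the pressure, which are continuous in the parameters. Theorem~\ref{THM-removal} transfers this to $h=0$ for local observables, and Proposition~\ref{P:cluster} reduces the condensate to local observables. The hypothesis $U>0$ is essential in Theorem~\ref{THM-removal}, where it allows us to insert a bar. For the ideal gas with $\mu<0$ one has $\av{n_0}_h-\av{n_0}_0=h^2/\mu^2$, which is not uniformly small.

\subsection{Relevance and discussion}\label{sec-discussion}
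In terms of the mode occupations $\hat n_k$ and their sum $N$, the momentum-diagonal part of the interaction in \eqref{H} is $\frac U{2|\L|}(2N^2-N-\sum_k\hat n_k^2)$. This is the energy introduced by Huang, Yang and Luttinger \cite{HYL}. Its rigorous solution is due to van den Berg, Lewis and Pul\'e \cite{BLP}, and the condensate appears with a jump. Adams and Dickson \cite{AD} replace mode occupations by cycle counts and again find a pressure that is not $C^1$. Several other approximations also give a first-order transition \cite{RS}. Physicists regard this as an artefact and expect a continuous transition of XY type. They also expect the ground-state transition between superfluid and Mott insulator to be continuous \cite{FWGF}. Theorems~\ref{THM-cond}--\ref{THM-crit} confirm the continuity in both cases. To our knowledge it had not been proved for any Bose gas with local kinetic energy and short-range interaction in three dimensions.

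Earlier rigorous work concerns either mean-field models, such as the Bose--Hubbard model on the complete graph \cite{BD}, or the existence of the phases. Reflection positivity gives BEC for hard-core bosons at half filling \cite{DLS,KLS}, but it is not available for \eqref{H}. Mott phases are studied in \cite{FFU}. For the continuum gas, K\"onig \cite{Koe} has extended the variational formula of \cite{ACK} for the free energy to all densities. Recent preprints of OpenAI \cite{OAI} give BEC for dilute hard spheres in the thermodynamic limit, in the ground state and at a small positive temperature. They do not address the transition.

Theorem~\ref{THM-cond} also answers a second question for this model. For continuum gases, Lieb, Seiringer and Yngvason \cite{LSY} and S\"ut\H{o} \cite{Sut} proved that BEC implies spontaneous breaking of the gauge symmetry, and that the latter is equivalent to BEC in a field that is removed after the thermodynamic limit. Their arguments leave open whether symmetry breaking implies BEC without a field. Here it does, and the two order parameters coincide at every point of $\Pcal_d$.

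Several of our ideas have precedents. Switching between two copies is the basic tool for random currents \cite{Aiz}. It appears for matchings in \cite{HL} and for the classical XY model in \cite{EL}. Lemma~\ref{L:path} is a bosonic form of a path identity of Heilmann and Lieb \cite{HL}, and \eqref{same} parallels the link between double-dimer loops and monomer correlations used in \cite{QT}. Bars that reverse the direction of time come from loop representations of quantum spin systems \cite{AN,Uel}. The plan of combining an infrared bound with a comparison of two states is that of Aizenman, Duminil-Copin and Sidoravicius \cite{ADS} for the Ising model, although we have neither reflection positivity nor monotonicity in the parameters. Excluding coexistence by swapping long paths and then reconnecting them goes back to Sheffield \cite{She} and, for three-dimensional dimers, to Chandgotia, Sheffield and Wolfram \cite{CSW}.

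Proposition~\ref{P:colour} relies on the interaction being on-site, so we make no claim about potentials of positive range. The hard-core case $U=\infty$ is not covered either. Our condensate is the occupation of the zero mode, and we do not compare it with the mass in long cycles that is used in \cite{AD}. Finally, we do not determine critical exponents, and we do not show that the susceptibility is finite everywhere outside the closure of $\mathcal C$.

\section{Proof of the correlation inequalities}\label{sec-proofs1}

\subsection{Proof of Proposition~\ref{P:colour}}
The Poisson process of bars has density $U^b\exp\{-U\sum_x\int n^{(1)}n^{(2)}\,\d s\}$. Formula \eqref{weight} follows from
\[
\tfrac12n^{(1)}(n^{(1)}-1)+\tfrac12n^{(2)}(n^{(2)}-1)+n^{(1)}n^{(2)}=\tfrac12n(n-1)
\]
and from the fact that free weights factorise when a trajectory is cut.

Each bar consists of one sink and one source of each colour, and the trajectories are recovered by continuing each colour through the bar. Number the two sinks and the two sources of every bar at random. This replaces $U$ by $U/4$. The sum over coloured diagrams then becomes a sum over uncoloured strands that join sources to sinks in all possible ways, together with uncoloured closed strands, followed by a sum over the colourings in which the two sinks of each bar differ and so do its two sources. These constraints decouple over the components. Apart from them, the colouring enters only through $h_1^{v_1}h_2^{v_2}$. Legs play no role in the argument. \qed

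\subsection{Proof of Proposition~\ref{P:switch} -- switching}
We identify a leg with its operator, and a finite set of legs with the product of their operators.

\begin{lemma}\label{L:path}
Let $\xi,\xi'$ be two legs. There are a positive measure $W(\d\gamma)$, independent of the fields, and functions $z_h(\gamma,B)\ge0$, indexed by finite sets $B$ of further legs, with the following properties.
\begin{enumerate}
\item Insert $\xi$, $\xi'$, the legs $A$ in colour $1$ and the legs $B$ in colour $2$. For either prescribed colour of $\xi$, the diagrams in which one component joins $\xi$ to $\xi'$ have total weight
\[
\int W(\d\gamma)\,z_{h_1}(\gamma,A)\,z_{h_2}(\gamma,B).
\]
\item With the sign $+$ if one of $\xi,\xi'$ is a source and the other a sink, and the sign $-$ otherwise,
\begin{equation}\label{T}
T_h(B):=\int W(\d\gamma)\,z_h(\gamma,B)^2\le\pm\big(\av{\xi\xi'B}_h\av{B}_h-\av{\xi B}_h\av{\xi'B}_h\big).
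\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Fix the component $\gamma$ from $\xi$ to $\xi'$, and let $n^\gamma$ be its occupation number. Let $W(\d\gamma)$ consist of the free weights of its strands, the factor $\mathcal B(n^\gamma)$, and a factor $U$ for each bar at which it turns. If $\gamma$ uses only one half of a bar, the other half supplies the rest of the diagram with one source of each colour or with one sink of each colour.

If $n'$ is the occupation number of the rest, then
\[
\mathcal B(n^\gamma+n')=\mathcal B(n^\gamma)\,\mathcal B(n')\exp\Big\{-U\sum_x\int n^\gamma n'\,\d s\Big\}.
\]
Sum over the bars that $\gamma$ does not use. By the computation in the preceding proof, read backwards, the rest splits into two independent gases. Each sees the potential $Un^\gamma$ and the same legs left by $\gamma$. The first has in addition the legs $A$, and the second the legs $B$. Define $z_h(\gamma,B)$ as the total weight of one such gas divided by $Z(h)$. Nothing here depends on the colouring of $\gamma$.

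(2) Take $h_1=h_2=h$ and insert each leg of $B$ in both colours. Join the two copies of each such leg, as in one half of a bar. The two products in \eqref{T} are the weights of the diagrams in which $\xi$ has colour $1$ and $\xi'$ has colour $1$, respectively $2$.

If $\xi$ and $\xi'$ lie on different components, the component of $\xi'$ ends at a field vertex. Recolouring it preserves the weight, so these diagrams cancel in the difference. If one component joins $\xi$ to $\xi'$, it turns an even number of times exactly when one of them is a source and the other a sink. This determines the colour of $\xi'$. Hence the right-hand side of \eqref{T} is the weight of all diagrams joining $\xi$ to $\xi'$. By (1), $T_h(B)$ is the weight of those in which the joining component avoids $B$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:switch}]
(1) The two inequalities are \eqref{T} with $B=\emptyset$. Every configuration contributing to $\av{a_0}$ has exactly one more field source than field sinks. Summing this identity with the weights of the configurations gives $h\sum_x\int(G-F)\,\d s=m$.

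(2) Let $a_{i,x}$ be the operators of the gas of colour $i$. For $e=(x\to y,s)$ put
\[
Y_e=(a_{1,y}^*a_{2,x}-a_{2,y}^*a_{1,x})(s).
\]
Inserting $Y_e$ amounts to choosing a mark of type $e$ and forcing the colour to change there. The first term makes the orientation point away from the mark on both sides. The second term, which carries the sign $-1$, makes it point towards the mark.

Consider $\av{Y_eY_f}$ in the product state, and sum over colourings with the uncoloured diagram and the marks fixed. A closed component with exactly one mark has no colouring. An open component with exactly one mark has two, and they cancel. A component with both marks has two colourings, as it would without marks, and each has the sign $-1$. Therefore $I(e,f)=-\av{Y_eY_f}$. Since the gases are independent, this is \eqref{same}.

(3) For two creation or annihilation operators use (1). Next,
\[
2\big(\av{n_xn_y}-\av{n_x}\av{n_y}\big)=\E_{h,h}\big[(n^{(1)}-n^{(2)})(x,0)\,(n^{(1)}-n^{(2)})(y,0)\big].
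\]
Only pairs of particles on the same component contribute. By \eqref{same} the modulus is at most $2(G^2-F^2)(x-y)$, and $G\le C$.

Finally, $\av{n_xa_y}-\av{n_x}\av{a_y}=\av{(n_x^{(1)}-n_x^{(2)})a_{1,y}}$. Only particles on the component of the leg $a_{1,y}$ contribute, so the modulus is at most the weighted number of such particles at $(x,0)$. This number equals $\av{Y_{(x\to x,0)}a_{1,y}}=m\,(G-F)(x-y)$. Indeed, marks on other components contribute nothing, as before. A mark on the component of $a_{1,y}$ allows exactly one colouring, and its sign is $+1$ because the orientation points towards the leg. The case of $a_y^*$ follows by taking adjoints.
\end{proof}

\subsection{Proof of Theorem~\ref{THM-IR} and Proposition~\ref{P:cluster} -- infrared bound}

\begin{proof}[Proof of Theorem~\ref{THM-IR}]
For a component $\gamma$, let $S_\gamma$ be the number of its jumps in direction $\mathbf e_j$ minus the number in direction $-\mathbf e_j$. Every jump is read forward in time, regardless of its colour. Expand $\E_{h,h}\sum_\gamma S_\gamma^2\ge0$ over pairs of jumps. The diagonal terms give the expected number of jumps in the directions $\pm\mathbf e_j$, which is $4\beta|\L|G(\mathbf e_j)$.

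For the other terms we use \eqref{same}. Put $Df(z)=f(z+\mathbf e_j)-f(z-\mathbf e_j)$. At a fixed time difference $s$,
\[
\sum_z\sum_{\sigma,\sigma'=\pm1}\sigma\sigma'\Big[G(z+\sigma\mathbf e_j)\widetilde G(z-\sigma'\mathbf e_j)-F\big(z+(\sigma-\sigma')\mathbf e_j\big)F(z)\Big]=-\sum_z\big[DG\,D\widetilde G+(DF)^2\big].
\]
Therefore
\[
0\le4\beta|\L|G(\mathbf e_j)-2\beta|\L|\int_0^\beta\sum_z\big[DG\,D\widetilde G+(DF)^2\big](z,s)\,\d s .
\]
Dropping $(DF)^2$ and applying Parseval's identity gives \eqref{IR}.

Since $g_k(0)=\nu_k$ and $g_k(\beta)=\nu_k+1$, both $g_k(s)$ and $g_k(\beta-s)$ are at least $\nu_k/2$ for $s\le\min\{\beta,\nu_k/(2\kappa)\}$. Summing \eqref{IR} over $j$ and using $G(\mathbf e_j)\le G(0)$, we get
\[
\frac1{|\L|}\sum_k\omega(k)\,\nu_k^2\min\Big\{\beta,\frac{\nu_k}{2\kappa}\Big\}\le2dG(0).
\]
Split $A$ according to which term attains the minimum. H\"older's inequality on the two parts gives \eqref{IR2}.
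\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:cluster}]
We have $\Av_rG=|\L|^{-1}\sum_k\phi_r(k)\nu_k$, where $\phi_r(0)=1$ and $0\le\phi_r(k)\le\min\{1,C(r|k|)^{-2}\}$. Put $\delta=r^{-1/2}$. The momenta with $|k|>\delta$ contribute at most $C/r$.

Apply \eqref{IR2} to $A=\{0<|k|\le\delta\}$, where $\omega(k)\ge|k|^2/2$. Its second term is at most $C\delta^{2(d-1)/3}$. Its first term is at most $C\delta^{(d-2)/2}$ if $d\ge3$. If $d=2$ it is at most $C(L^{-1}\log L)^{1/2}$, because $\beta\ge L$. Hence, for $L$ large depending on $r$, and for all $h\in[0,1]$,
\begin{equation}\label{zero-mode}
0\le\Av_rG_h-\nu_0/|\L|\le Cr^{-1/4}.
\end{equation}
For $h=0$ this is the first assertion.

Let $h>0$. By Proposition~\ref{P:switch}(1), the $\kappa$-Lipschitz function $g_0(s)-|\L|m^2$ is non-negative and has integral at most $m/h$. Thus $\nu_0-|\L|m^2\le C/h$, and \eqref{zero-mode} gives $\Av_rG-m^2\le Cr^{-1/4}$ for $L\ge L(r,h)$. For $b=r^{-d}\sum_{x\in\{1,\dots,r\}^d}(a_x-m)$, the Cauchy--Schwarz inequality gives
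\[
m^2-\Av_rF=|\av{bb}|\le\av{bb^*}^{1/2}\av{b^*b}^{1/2}\le\Av_rG-m^2+r^{-d}.
\]
So we may take $\eps(r)=Cr^{-1/4}$.
\end{proof}

\subsection{Proof of Proposition~\ref{P:mixed} -- two different fields}
Cut the diagram at the two particles. This creates a source and a sink of equal colour at $(x,0)$, and likewise at $(y,0)$. If the particles were on one component, then some leg $\xi\in\{a_x,a_x^*\}$ is now joined to some leg $\xi'\in\{a_y,a_y^*\}$. The two remaining legs $\xi^*,\xi'^*$ form a set $A$ of colour $1$ and a set $B$ of colour $2$. By Lemma~\ref{L:path}(1) and the Cauchy--Schwarz inequality,
\[
I_{0,h}(x,y)\le\sum_{\xi,\xi',A,B}\int W(\d\gamma)\,z_0(\gamma,A)\,z_h(\gamma,B)\le\sum_{\xi,\xi',A,B}\sqrt{T_0(A)\,T_h(B)},
\]
and the sum has a bounded number of terms.

Up to its sign, the right-hand side of \eqref{T} has the form
\begin{equation}\label{det}
\av{O_xO'_y}\av{o_xo'_y}-\av{O_xo'_y}\av{o_xO'_y}.
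\end{equation}
Here $(O_x,o_x)=(n_x,\xi^*)$ if $\xi^*$ belongs to the inserted set, and $(O_x,o_x)=(\xi,1)$ otherwise. The pair $(O'_y,o'_y)$ is defined in the same way. All factors in \eqref{det} are bounded by Lemma~\ref{L:moments}(1), so $T_0(A)\le C$. Moreover \eqref{det} vanishes if each two-point function is replaced by the product of its one-point functions. Hence Proposition~\ref{P:switch}(3) gives $T_h(B)\le C(G_h-F_h)(x-y)$. \qed

\section{Proofs: removal of the field and continuity of the transition}\label{sec-proofs2}

\subsection{Absence of drift}\label{sec-drift}
Choose $\lceil\beta\rceil$ equally spaced \emph{observation times} on the time circle. Their spacing is at least $\beta_0/2$. Put $\Vcal=\lceil\beta\rceil|\L|$.

Fix $x\in\Z^d$, a shortest lattice path $\pi$ from $0$ to $x$, a duration $\tau\in[0,\beta_0/5]$, and a set $J\subset\{1,\dots,K\}$. Let $t$ be an observation time and let $y$ be a site with $n(y,t)\in J$. A \emph{run} from $(y,t)$ is a piece of a strand over the time interval $[t,t+\tau]$ that starts at $y$ and makes exactly the jumps of $y+\pi$. For $x=0$ and $\tau=0$ a run is simply a particle at $(y,t)$. The runs are determined by the uncoloured diagram, and at most $K$ of them start from any $(y,t)$. Let $R_i$ be the number of runs of colour $i$.

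\begin{prop}\label{P:drift}
$\displaystyle\lim_{h\downarrow0}\ \limsup_{L\to\infty}\ \sup_{\Kcal_L}\ \Vcal^{-1}\big|\E_{0,h}[R_1-R_2]\big|=0.$
\end{prop}

\begin{proof}
Fix $\eta\in(0,1)$. We choose, in this order, a side length $r$, cut-offs $K'$ and $\tau'$, an integer $\ell$, a small $h$, and a large $L$. All choices will be uniform on $\Kcal_L$. We then derive a contradiction from
\begin{equation}\label{assume}
\big|\E_{0,h}[R_1-R_2]\big|\ge4\eta\Vcal .
\end{equation}

\medskip
\noindent\textbf{Step 1: Rising runs.}
When travelling along a component, let the \emph{height} increase by one at each run that is crossed forward in time, and decrease by one at each run that is crossed backward. The \emph{arm} of a run is the path that starts at its earlier end with height $0$, crosses the run, and continues along the component. Call a run \emph{rising} if its arm crosses at least $\ell$ runs, the first $\ell$ of them are distinct, and the height is positive after each of these $\ell$ runs. The run itself counts as the first. These notions do not involve colours.

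The contribution of a component to $R_1-R_2$ is its total change of height in the direction of its orientation. By Proposition~\ref{P:colour}, closed components contribute zero on average, also under $\P_{0,h}$.

Traverse an open component so that its height goes from $0$ to some $\Delta\ge0$. For each $i=1,\dots,\Delta$ consider the last step from height $i-1$ to height $i$. After that step the height stays at least $i$. Hence all but at most $\ell$ of these $\Delta$ runs are rising. The expected number of open components is $h\beta|\L|m_h\le Ch\Vcal$. So \eqref{assume} implies that the expected number of rising runs is at least $(4\eta-C\ell h)\Vcal$.

\medskip
\noindent\textbf{Step 2: Nearby rising runs on different components.}
Place $\lfloor L/r\rfloor^d$ disjoint cubes of side $r$ in $\L$. A \emph{cell} is a pair $(Q,t)$ of such a cube and an observation time. There are at most $\Vcal r^{-d}$ cells. A run belongs to $(Q,t)$ if it starts in $Q$ at time $t$.

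By Propositions~\ref{P:mixed} and~\ref{P:cluster} and Jensen's inequality, for $L\ge L(r,h)$ the expected number of ordered pairs of runs of a given cell that lie on one component is at most
\begin{equation}\label{pairs}
K^2r^d+Cr^{2d}\sqrt{\eps(r)} .
\end{equation}
The first term accounts for pairs that start at the same site. Fix $r$ so that \eqref{pairs} is at most $2\eta^2r^{2d}$.

Call $(Q,t)$ \emph{quiet} if $n(\cdot,t)\le K'$ on $Q$ and no jump, bar or field vertex involves a site of $Q$ during $[t-\tau',t]$. By Lemma~\ref{L:moments}(1), the mean occupation and the mean rates of these events at a site are bounded. So a cell fails to be quiet with probability at most $Cr^d(1/K'+\tau')$. Fix $K'$ and $\tau'\in(0,\beta_0/5]$ so that this is at most $\eta/K$.

Let $N_c$ be the number of rising runs of the cell $c$ if $c$ is quiet, and $0$ otherwise. Cells that are not quiet contain at most $\eta\Vcal$ runs on average, and at most $Kdr\Vcal/L$ runs belong to no cell. For $h$ small and $L$ large, Step~1 therefore gives $\sum_c\E_{0,h}N_c\ge2\eta\Vcal$. By the Cauchy--Schwarz inequality,
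\[
\sum_c\E_{0,h}N_c^2\ge4\eta^2r^d\Vcal .
\]
By \eqref{pairs}, pairs on a common component contribute at most $2\eta^2r^d\Vcal$ to this sum.

Let $X'$ be the number of quiet cells that contain two rising runs on different components. Each cell has at most $K^2r^{2d}$ ordered pairs of runs. So $\E_{0,h}X'\ge2\theta\Vcal r^{-d}$ with $\theta=\eta^2/K^2$. Since $X'\le\Vcal r^{-d}$, we obtain
\begin{equation}\label{many}
\P_{0,h}\big(X'\ge\theta\Vcal r^{-d}\big)\ge\theta .
\end{equation}

\medskip
\noindent\textbf{Step 3: Passing to equal fields.}
By \eqref{weight}, $\P_{0,h}$ is $\P_{h,h}$ conditioned on $\{v_1=0\}$. Since $\partial_h\log Z=2\beta|\L|m$, this event has probability $Z(0)/Z(h)\ge\e^{-Ch\Vcal}$.

Call a cell \emph{good} if it is quiet and contains two rising runs of different colours, neither of which is among the first $\ell$ runs on the arm of the other. Let $X$ be the number of good cells. The variable $X'$ is a function of the uncoloured diagram. Given that diagram, each cell counted by $X'$ is good with $\P_{h,h}$-probability at least $1/2$. Conditional Jensen and \eqref{many} yield
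\begin{equation}\label{lower}
\log\E_{h,h}\,\e^{X/\ell}\ge\log\E_{h,h}\,\e^{X'/(2\ell)}\ge\frac{\theta\Vcal}{2\ell r^d}-Ch\Vcal+\log\theta .
\end{equation}

\medskip
\noindent\textbf{Step 4: Valleys are sparse.}
A \emph{valley} is a pair of rising runs whose earlier ends are joined by a part of a component that contains no run. Thus the height at a valley is strictly smaller than the height after each of the next $\ell$ runs, in either direction. If two valleys were separated by at most $\ell$ runs along a component, each would be strictly lower than the other. Hence, after fixing a direction on each component, we can assign to every valley the $\ell$ runs that follow it, and these sets are disjoint. So every diagram has at most $K\Vcal/\ell$ valleys.

\medskip
\noindent\textbf{Step 5: Inserting a bar.}
Let $c=(Q,t)$ be a good cell of a diagram $\mathsf D$. Label the particles at time $t$ at random, and choose a pair of runs as in the definition of a good cell by a fixed rule. Let $y$ and $y'$ be the starting sites of the runs of colours $1$ and $2$. Since $c$ is quiet, their particles rest at $y$ and $y'$ during $[t-\tau',t]$.

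Replace these two resting segments as follows. In the first third of the interval, the particle of colour $1$ walks to $y'$ along a fixed shortest path in $Q$. In the second third, one bar is placed between the two particles. In the last third, the particle of colour $1$ walks back to $y$. Call the new diagram $\mathsf D'$. We record three properties.

(a) \emph{The cost is bounded.} Given $c$, the diagram $\mathsf D$ and the new jump and bar times can be read off from $\mathsf D'$, because the inserted events are the only ones in $Q$ during $[t-\tau',t]$. The total duration of the strands is unchanged. By \eqref{weight}, the weight of $\mathsf D'$ is at least $U\e^{-UK'\tau'}$ times the weight of $\mathsf D$ times Lebesgue measure on the new times. Integrating over these times gives a factor of at least
\[
c_0=M^{-1}\e^{-MK'\tau'}\,\frac{(\tau'/3)^{2dr+1}}{((dr)!)^2}>0 .
\]
This constant does not depend on $\ell$, $h$ or $L$.

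(b) \emph{The chosen runs form a valley of $\mathsf D'$.} No run meets the time interval $[t-\tau',t)$, so $\mathsf D$ and $\mathsf D'$ have the same runs. An arm that passes through one of the two replaced segments crosses the adjacent chosen run immediately before or immediately after doing so. By the definitions of rising and good, neither chosen arm does this before completing its $\ell$-th run. So both runs are still rising. Their earlier ends are now joined through the two strands that begin at the new bar.

(c) \emph{$X(\mathsf D')\ge X(\mathsf D)-4\ell-1$.} No cell other than $c$ ceases to be quiet, and no run changes its colour. The list of the first $\ell$ runs on an arm changes only if that arm passes through a replaced segment before completing the list. For each of the two segments and each of the two directions, at most $\ell$ arms do so.

Let $0\le u\le1/\ell$. By (a)--(c),
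\[
c_0\,\E_{h,h}\big[\mathbf 1\{c\text{ is good}\}\,\e^{uX}\big]\le\e^5\,\E_{h,h}\big[\mathbf 1\{\text{two runs of }c\text{ form a valley}\}\,\e^{uX}\big].
\]
Sum over $c$ and use Step~4. With $C_1=\e^5K/c_0$ we get $\frac{\d}{\d u}\log\E_{h,h}\,\e^{uX}\le C_1\Vcal/\ell$. Therefore
\begin{equation}\label{upper}
\log\E_{h,h}\,\e^{X/\ell}\le C_1\Vcal/\ell^2 .
\end{equation}

Fix $\ell\ge4C_1r^d/\theta$. Then \eqref{lower} and \eqref{upper} give
\[
\frac{\theta}{4\ell r^d}\le Ch+\frac{\log(1/\theta)}{\Vcal}.
\]
This is false for all sufficiently small $h$ and all large $L$.
\end{proof}

\subsection{Proof of Theorem~\ref{THM-removal}}
First apply Proposition~\ref{P:drift} with $x=0$, $\tau=0$ and $J=\{j\}$. By translation invariance in space and time,
\[
\E_{0,h}\big[(n^{(1)}-n^{(2)})(0,0)\,\mathbf 1\{n(0,0)=j\}\big]\longrightarrow0
\]
for each $j$, in the uniform sense of the theorem. Now
\[
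n^{(1)}(n^{(1)}-1)-n^{(2)}(n^{(2)}-1)=(n^{(1)}-n^{(2)})(n-1).
\]
Sum over $j$ with weights $1$ and $j-1$, and bound the tails by Lemma~\ref{L:moments}(2). This proves the theorem for $O=n_0$ and $O=n_0(n_0-1)$.

Now let $x\ne0$, $q=|x|_1$ and $\tau>0$. In this paragraph constants may depend on $x$. Let $\mathcal R_i$ be the set of runs of colour $i$ from $(0,0)$, without any restriction on $n(0,0)$. Deleting such a run $\zeta$ leaves a sink at $(0,0)$ and a source at $(x,\tau)$. By \eqref{weight}, with $(h_1,h_2)=(0,h)$,
\[
\frac{\tau^q}{q!}\,G_{h_i}(x,\tau)=\E_{0,h}\sum_{\zeta\in\mathcal R_i}\exp\Big\{(2d-\mu)\tau+U\int_0^\tau\big(n(\zeta(s),s)-1\big)\,\d s\Big\}.
\]
Let $\Theta=\sum_{z\in\pi}\sup_{0\le s\le\beta_0}n(z,s)$. Then $|\mathcal R_i|\le\Theta$, and the exponent has modulus at most $C\tau(1+\Theta)$. By Lemma~\ref{L:moments}(2), $\Theta$ has a uniformly bounded exponential moment. Hence the event $\{\Theta>\tau^{-1/2}\}$ contributes $O(\tau^{q+1})$, with or without the exponential factor. On its complement that factor is $1+O(\sqrt\tau)$. Since $G$ is Lipschitz in time,
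\[
\E_{0,h}|\mathcal R_i|=\frac{\tau^q}{q!}\big(G_{h_i}(x)+O(\sqrt\tau)\big).
\]
Imposing $n(0,0)\in J=\{1,\dots,K\}$ changes the left-hand side by at most $C/K$. Thus
\[
|G_h(x)-G_0(x)|\le C\sqrt\tau+\frac{q!}{\tau^q}\Big(\frac CK+\frac{|\E_{0,h}[R_1-R_2]|}{\Vcal}\Big).
\]
Apply Proposition~\ref{P:drift}, then let $K\to\infty$, and finally let $\tau\downarrow0$. \qed

\subsection{Proof of Theorem~\ref{THM-cond} -- the condensate}
By Proposition~\ref{P:cluster}, for $L\ge L(r,h)$,
\[
|\varrho_L^{\rm cond}-m_h^2|\le2\eps(r)+|\Av_rG_0-\Av_rG_h| .
\]
Theorem~\ref{THM-removal}, followed by $r\to\infty$, shows that
\[
\lim_{h\downarrow0}\limsup_{L\to\infty}\sup_{\Kcal_L}\big|(\varrho_L^{\rm cond})^{1/2}-m_h\big|=0.
\]
Since $p_L$ is convex in $h$ and $\partial_hp_L=2m_h$,
\[
m_h\le\frac{p_L(2h)-p_L(h)}{2h}\le m_{2h}.
\]
We may let $\beta\to\infty$ in these estimates, and by Lemma~\ref{L:moments}(4) we may replace $p_L$ by $p$. So for every compact $\Kcal\subset\Pcal_d$,
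\[
\lim_{h\downarrow0}\ \limsup_{L\to\infty}\ \sup_{\Kcal}\Big|(\varrho_L^{\rm cond})^{1/2}-\frac{p(2h)-p(h)}{2h}\Big|=0 .
\]
The first term does not depend on $h$, and the second does not depend on $L$. Hence both converge uniformly on $\Kcal$, and to the same limit. The second term is continuous in $(\beta,\mu,U)$ and tends to $m^*$. \qed

\subsection{Proof of Theorem~\ref{THM-first} -- density and energy}
We need a bound on fluctuations in a positive field.

\begin{lemma}\label{L:var}
Let $h>0$. For a single gas, let $\Phi$ be either the total number $\mathcal N$ of jumps and field vertices, or $\sum_x\int_0^\beta\psi(n(x,s))\,\d s$ with a $1$-Lipschitz function $\psi$. Then $\Var\Phi\le C\beta|\L|/h$.
\end{lemma}

\begin{proof}
Let $\Phi_i$ be the value of $\Phi$ in colour $i$, so that $2\Var\Phi=\E_{h,h}(\Phi_1-\Phi_2)^2$. Given the uncoloured diagram, $\Phi_1-\Phi_2$ has mean zero. Recolouring a component $\gamma$ changes it by at most $2(T_\gamma+N_\gamma+v_\gamma)$, where $T_\gamma$ is the total duration of $\gamma$, $N_\gamma$ its number of jumps, and $v_\gamma\in\{0,2\}$ its number of field vertices. The Efron--Stein inequality gives
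\[
\Var\Phi\le C\,\E_{h,h}\sum_\gamma(T_\gamma^2+N_\gamma^2+v_\gamma).
\]
The expected numbers of jumps and field vertices are at most $C\beta|\L|$. The remaining terms are sums and integrals of $I(e,f)$. By \eqref{same}, $I(e,f)$ is at most $C$ times a sum of four terms of the form $G-m^2$, $\widetilde G-m^2$ or $m^2-F$. By Proposition~\ref{P:switch}(1), each of them has space-time integral at most $m/h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM-first}]
(1) Lemma~\ref{L:var} with $\psi(n)=n$ gives $0\le\partial_\mu^2p_L\le C/h$. Hence $\av{n_0}_h$ differs by at most $Ch$ from
\[
h^{-2}\big(p_L(\mu+h^2,h)-p_L(\mu,h)\big).
\]
For fixed $h$ this quotient converges locally uniformly to a continuous function. By Theorem~\ref{THM-removal} we conclude, exactly as for the condensate, that $\varrho_L$ converges locally uniformly to a continuous limit. Integrating $\partial_\mu p_L=\varrho_L$ at $h=0$ and passing to the limit gives $\varrho=\partial_\mu p$.

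(2) Restrict $\beta$ to a compact interval, on which the constants may now depend, and fix $h>0$. Rescale time to the unit circle. The law of a single gas then has density proportional to $\beta^{\mathcal N}\e^{-\beta V}$ with respect to a measure that does not depend on $\beta$, where
\[
V=\sum_x\int_0^1\Big(\frac U2n(n-1)+(2d-\mu)n\Big)(x,s)\,\d s .
\]
With $\Xi=\mathcal N/\beta-V$ we have
\[
-\av H_h=\partial_\beta\log Z=\E\,\Xi,\qquad \partial_\beta^2\log Z=\Var\Xi-\beta^{-2}\E\mathcal N .
\]
Since $|\av H_h|+\E\mathcal N\le C|\L|$, it follows that $\int\Var\Xi\,\d\beta\le C|\L|$.

Let $V_K$ be $V$ with $n$ replaced by $\min\{n,K\}$. For $\Phi=\mathcal N$ or $\Phi=V_K$, Lemma~\ref{L:var} gives
\[
|\partial_\beta\E\Phi|\le(\Var\Phi\,\Var\Xi)^{1/2}\le C(K,h)\,(|\L|\Var\Xi)^{1/2}.
\]
So $\E\Phi/|\L|$ is H\"older continuous in $\beta$ with exponent $1/2$, uniformly in $L,\mu,U$. Also $\E|V-V_K|\le C|\L|/K$ by Lemma~\ref{L:moments}(2). Hence, for fixed $h$, the functions $\beta\mapsto\av H_h/|\L|$ are equicontinuous. They are therefore uniformly approximated by difference quotients of $-\beta p_L$ in $\beta$, and these converge locally uniformly to continuous functions.

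The energy density is a linear combination of $G(0)$, the $G(\mathbf e_j)$, $\av{n_0(n_0-1)}$ and $hm$. By Theorem~\ref{THM-removal}, $\av H_h/|\L|-e_L$ is uniformly small for small $h$ and large $L$. Thus $e_L$ converges locally uniformly to a continuous function, which must be $-\partial_\beta(\beta p)$. Together with (1), both partial derivatives of $p$ are continuous.
\end{proof}

\subsection{Proof of Theorem~\ref{THM-crit} -- the critical points}
Here $h=0$. Let $\mu<0$. In the representation of $G(x,s)$, drop all interactions that involve the open trajectory. This gives $\chi_L\le\int_0^\infty\e^{\mu T}\,\d T=1/|\mu|$. Since $g_0$ is non-negative and $\kappa$-Lipschitz,
\begin{equation}\label{nu-chi}
|\L|\varrho_L^{\rm cond}=\nu_0\le\chi_L/\beta_0+\kappa .
\end{equation}
So $\varrho^{\rm cond}=0$ for $\mu<0$, also when $\beta=\infty$.

Let $\mu\ge0$ and let $L$ be even. Then $\omega$ vanishes only on $\{0,\pi\}^d$, and $\nu_k\le\nu_0$ for all $k$ because $G\ge0$. Apply \eqref{IR2} to all the other momenta. If $\beta=\infty$, first let $\beta\to\infty$, which removes the first term. Letting $L\to\infty$ gives
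\[
2^d\varrho^{\rm cond}\ge\varrho-C_d(\varrho/\beta)^{1/2}-C_d\,\varrho^{1/3}\big(\beta^{-1}+4d+2U\varrho\big)^{1/3},
\]
where $C_d$ depends only on $d$. The right-hand side is positive for large $\varrho$. The trial state with $j$ particles on each site gives $p\ge(\mu-2d)j-Uj(j-1)/2$ for every $j$. By convexity, $\varrho\to\infty$ as $\mu\to\infty$. So $\mathcal C$ contains all large $\mu$. The other assertions about $\mathcal C$ and $\varrho^{\rm cond}$ follow from Theorem~\ref{THM-cond}.

Finally let $\beta<\infty$. For space-time points $\mathsf x,\mathsf y,\mathsf z$,
\[
\av{a^*_{\mathsf x}a_{\mathsf y}n_{\mathsf z}}-\av{a^*_{\mathsf x}a_{\mathsf y}}\av{n_{\mathsf z}}=\av{a^*_{1,\mathsf x}a_{1,\mathsf y}(n^{(1)}_{\mathsf z}-n^{(2)}_{\mathsf z})}.
\]
Only particles on the component from $\mathsf x$ to $\mathsf y$ contribute. Recolouring the part of that component beyond such a particle shows that their weighted number is
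\[
\av{a^*_{1,\mathsf x}\,a^*_{2,\mathsf z}a_{1,\mathsf z}\,a_{2,\mathsf y}}=\av{a^*_{\mathsf x}a_{\mathsf z}}\av{a^*_{\mathsf z}a_{\mathsf y}} .
\]
Integrating over $\mathsf x$ and $\mathsf z$ gives $|\partial_\mu\chi_L|\le\chi_L^2$. Thus $1/\chi_L$ is $1$-Lipschitz in $\mu$. For $\mu'\in\mathcal C$, \eqref{nu-chi} shows that $\chi_L(\mu')\to\infty$. Hence $\liminf_L\chi_L(\mu)\ge|\mu-\mu'|^{-1}$, and we let $\mu'\to\mu_{\rm c}$. \qed

\appendix
\section{Moment bounds and the limiting pressure}\label{app}
In finite volume the quartic term dominates the rest of the Hamiltonian. Hence all moments of the particle number are finite, and the expansions and derivatives used above are justified.

\begin{lemma}\label{L:moments}
Let the parameters lie in $\Kcal_L$ and let $0\le h\le1$.
\begin{enumerate}
\item $\av{n_x^2}\le C$. More generally, consider on any finite set
\[
H'=-\sum_{x\ne y}t_{xy}a_x^*a_y+\sum_x\Big(\frac U2n_x(n_x-1)-\mu_xn_x-h_x(a_x+a_x^*)\Big),\qquad t_{xy}=t_{yx}\ge0 .
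\]
Its Gibbs state $\av\cdot'$ satisfies such a bound, with a constant that depends also on upper bounds for $\sum_yt_{xy}$, $|\mu_x|$ and $|h_x|$.
\item For a single gas, $\E\exp\{\sup_{0\le s\le\beta_0}n(x,s)\}\le C$.
\item Each $g_k$ is non-negative and convex, $g_k(\beta)=g_k(0)+1$, and $|g_k'|\le\kappa$. Consequently $G\le G(0)+1$, and $G(x,\cdot)$ is $\kappa$-Lipschitz.
\item The pressure $p_L$ converges uniformly on $[\beta_0,\infty]\times[-M,M]\times[M^{-1},M]\times[0,1]$ to a continuous function of $(\beta,\mu,U,h)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The restriction $\beta\ge L$ in $d=2$ is not used here.

(1) By the spectral theorem, $s\mapsto\av{a_x^*(s)a_x}'$ is non-negative and convex. Its values at $\beta$ and at $0$ differ by $1$, so its derivative at $0$ is at most $1/\beta$. Computing this derivative gives
\[
U\av{n_x(n_x-1)}'\le\beta^{-1}+\mu_x\av{n_x}'+\sum_yt_{xy}\av{a_y^*a_x}'+h_x\av{a_x}' .
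\]
With $\bar n=\max_y\av{n_y}'$, the right-hand side is at most $C(1+\bar n)$. At a maximising site the left-hand side is at least $U(\bar n^2-\bar n)$. So $\bar n\le C$, and the claim follows.

(2) Let $\mathcal N_x$ count the jumps and field vertices that involve $x$ during $[0,\beta_0]$. Then
\[
\sup_{0\le s\le\beta_0}n(x,s)\le\Upsilon:=\mathcal N_x+\beta_0^{-1}\int_0^{\beta_0}n(x,s)\,\d s .
\]
Obtain $H'$ from $H$ by multiplying the hopping amplitudes and the field at $x$ by $\e$, and adding $1/\beta_0$ to the chemical potential at $x$. Let $Z'$ be its partition function. H\"older's inequality for traces, the convexity of $\log\Tr\exp$, and (1) give
\[
\E\,\e^{\Upsilon}=\frac{\Tr\big(\e^{-\beta_0H'}\e^{-(\beta-\beta_0)H}\big)}{Z}\le\Big(\frac{Z'}Z\Big)^{\beta_0/\beta}\le\e^{\beta_0\av{H-H'}'}\le C .
\]

(3) If $\hat a_k$ annihilates the normalised plane wave with momentum $k$, then $g_k(s)=\av{\hat a_k^*(s)\hat a_k}$. As in (1), this gives the first three assertions and $g_k'(0)\le1/\beta\le g_k'(\beta)$. Moreover,
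\[
g_k'(\beta)-g_k'(0)=\av{[\hat a_k,[H,\hat a_k^*]]}=2\sum_j(1-\cos k_j)-\mu+2UG(0).
\]
Hence $|g_k'|\le\kappa$. The statements about $G$ follow by Fourier inversion.

(4) By (1), switching off the hopping across $b$ bonds changes $\log Z$ by at most $C\beta b$. Cut $\L$ in this way into cubes of side $l$ and left-over single sites. If $p^{(l)}$ is the pressure of one such cube, we obtain $|p_L-p^{(l)}|\le C(1/l+l/L)$. Each $p^{(l)}$ is continuous on the stated compact set, including at $\beta=\infty$.
\end{proof}

\end{document}
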